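\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rems}{Remarks}[section]

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\perf}{{\rm perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Spherical varieties in odd characteristic]{Singularities and cohomology of arbitrary spherical varieties in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in odd characteristic every spherical variety is $F$-nilpotent, whatever its generic stabiliser group scheme. In particular, its perfection is Cohen--Macaulay. We show that the vanishing and extension theorems known in characteristic $0$ hold for all these varieties up to a power of Frobenius. We deduce that a spherical variety in odd characteristic is globally $F$-regular as soon as it is Frobenius split. The first and the last statement are false in characteristic $2$.
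\end{abstract}

\maketitle

\section*{Introduction}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $G$ is a connected reductive $k$-group, $B$ is a Borel subgroup and $T\subseteq B$ is a maximal torus. A \emph{spherical variety} is a normal $G$-variety with a dense $B$-orbit. Its open $G$-orbit is $G/H$ for a closed subgroup scheme $H$ which need not be reduced. In characteristic $0$ spherical varieties have rational singularities \cite{Po}, and semi-ample line bundles on the complete ones have no higher cohomology. We ask what is left of this in characteristic $p$ when nothing is assumed about $H$.

The known results rest on the construction of a Frobenius splitting. This was done for group embeddings in \cite{Str,Rit}, for wonderful symmetric varieties in \cite{DS}, and for reductions modulo large primes in \cite{BriI}. Tange \cite{Ta} treated all embeddings of a class of homogeneous spaces which contains the symmetric spaces for $p\ne2$ and is stable under parabolic induction. No such method can reach all spherical varieties, because cohomology vanishing fails for varieties of unseparated flags \cite{HL}. It also fails for some reduced $H$, see Remark~\ref{rems}.3.

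We show that for $p\ne2$ all such failures are killed by Frobenius. Let $X$ be any spherical variety in odd characteristic.
\begin{enumerate}[(1)]
\item $X$ and all its $G$-orbit closures are $F$-nilpotent (Theorem~\ref{thm.nil}). This is the analogue ``up to Frobenius'' of having rational singularities.
\item Up to a power of Frobenius, the higher direct images of $\mc O_X$ under proper morphisms vanish, semi-ample line bundles have no higher cohomology, their sections extend from orbit closures, and the theorems of Kodaira and Grauert--Riemenschneider hold (Theorem~\ref{thm.van}).
\item If $X$ is Frobenius split, then it is globally $F$-regular (Theorem~\ref{thm.reg}).
\end{enumerate}

The proofs use no splitting and no resolution. We work with \'etale cohomology with coefficients in $\Fp$, which does not change when a complete variety is replaced by the fixed point set of a connected unipotent group. For a projective spherical variety and a maximal unipotent subgroup this set is a union of toric varieties, and it is acyclic because the valuation cone is convex. To pass from this global fact to singularities we prove a slice theorem: up to smooth and purely inseparable morphisms, every spherical singularity is the vertex of a cone over a projective spherical variety. This is where $p\ne2$ is needed.

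The use of $\Fp$-sheaves to study singularities is due to Cass \cite{Ca}, Cass and Louren\c{c}o \cite{CL}, who apply it to Schubert varieties, and Bhatt, Blickle, Lyubeznik, Singh and Zhang \cite{BBLSZ}. The criterion for cones comes from \cite{ST,MM}. We depend throughout on Knop's characteristic-free theory of spherical varieties.

Section~\ref{s.prelim} lists the results that we quote. The slice theorem is proved in Section~\ref{s.local} and the acyclicity in Section~\ref{s.acyclic}. Section~\ref{s.main} contains the three main theorems and the counterexamples.

\section{Preliminaries}\label{s.prelim}
Varieties are irreducible. Stabilisers, fibres and fixed point sets carry the reduced structure unless we call them schematic. The letter $q$ denotes a power of $p$. We put $U=R_uB$, and $U^-$ is the opposite group. The derived group of $L$ is $DL$. An \emph{eigenvector} is a nonzero $B$-semi-invariant. A finite bijective morphism induces isomorphisms of perfections and of \'etale cohomology groups.

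\subsection{Frobenius nilpotence}
Let $X$ be a variety of dimension $d$ and let $(A,\mf m)$ be its local ring at a closed point $x$. Then $X$ is \emph{$F$-nilpotent} at $x$ if the Frobenius $F$ is nilpotent on $H^i_{\mf m}(A)$ for $i<d$ and on the tight closure of $0$ in $H^d_{\mf m}(A)$. By \cite[Lem.~2.3]{ST} this means that the Cartier operator $C$ is nilpotent near $x$ on the dual coherent sheaves
$$\mc M^i=h^{-i}(\omega_X^\bullet)\quad(i<d),\qquad \mc M^d=\omega_X/\tau(\omega_X),$$
where $\tau(\omega_X)$ is the parameter test module. We use the following facts.
\begin{enumerate}[(N1)]
\item $F$-nilpotence ascends and descends along smooth morphisms \cite{KMPS}. It only depends on $A_\perf$: it says that $H^i_{\mf m}(A_\perf)=0$ for $i<d$, and that no nonzero class in $H^d_{\mf m}(A_\perf)$ is killed by all $p$-power roots of some nonzero element.
\item An $F$-nilpotent Frobenius split variety is $F$-rational \cite[Sect.~2]{ST}. An $F$-rational variety is normal and Cohen--Macaulay, and it is strongly $F$-regular if it is Gorenstein \cite{HH}.
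\item If $f:X\to S$ is proper and $R^if_*\Fp=0$, then $F$ is nilpotent on $R^if_*\mc O_X$. This follows from the Artin--Schreier sequence, see \cite[Sect.~10]{BL}.
\end{enumerate}
We call a complete $k$-scheme $Y$ \emph{acyclic} if $H^0(Y,\Fp)=\Fp$ and $H^i(Y,\Fp)=0$ for $i>0$. Complete toric varieties are acyclic, by the Artin--Schreier sequence.

\begin{lem}\label{lem.fixed}
Let a connected unipotent group $N$ act on a complete reduced scheme $Y$. Then $H^*(Y,\Fp)\cong H^*(Y^N,\Fp)$.
\end{lem}
\begin{proof}
Since $\mb P^m$ and $\mb P^{m-1}$ are acyclic, $H^*_c(\mb A^m,\Fp)=0$ for $m\ge1$. By Rosenlicht's theorem $Y\sm Y^N$ has a finite stratification by $N$-stable subvarieties which admit geometric quotients. The fibres of each quotient map $\pi$ are affine spaces of positive dimension, so $R\pi_!\Fp=0$ by base change. Hence $H^*_c(Y\sm Y^N,\Fp)=0$.
\end{proof}

\begin{lem}[{cf. \cite{ST}, \cite[Rem.~5.17]{MM}}]\label{lem.cone}
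Let $R=\bigoplus_{n\ge0}R_n\ne k$ be a finitely generated normal graded domain with $R_0=k$. If $\Spec R$ is $F$-nilpotent away from the vertex and $\Proj R$ is acyclic, then $\Spec R$ is $F$-nilpotent.
\end{lem}
\begin{proof}
The modules $\mc M^i$ are graded. The operator $C$ maps degree $n$ to degree $n/p$, and is zero in degrees prime to $p$. By assumption $C^e\mc M^i$ has finite length for some $e$, so for larger $e$ it is concentrated in degree $0$. In degree $0$ the operator $C$ is dual to $F$ on a subspace of $H^i_{\mf m}(R)_0$. This space is zero for $i\le1$ and equals $H^{i-1}(\Proj R,\mc O)$ for $i\ge2$. Now apply (N3).
\end{proof}

\subsection{Spherical embeddings}
Let $X$ be spherical with open orbit $G/H$. Then $B$ has finitely many orbits in $X$, so all $G$-orbits are spherical. Let $\Lambda$ be the lattice of weights of eigenvectors in $k(X)$. The eigenvector $f_\chi$ of weight $\chi$ is unique up to a scalar. By restriction to the $f_\chi$, the $G$-invariant $\mb Q$-valued valuations of $k(X)$ are identified with the rational points of a rational polyhedral convex cone $\mc V=\mc V(X)\subseteq\Lambda_{\mb R}^*$. Its interior $\mc V^\circ$ is nonempty. Every orbit closure is the centre of some $v\in\mc V$. If $X$ is affine, a valuation $v\in\mc V$ which is nonnegative on the eigenvectors of $k[X]$ has a centre in $X$. See \cite{Kn1} for all this. We also need the following results.
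\begin{enumerate}[(S1)]
\item A $G$-algebra $A$ is finitely generated if and only if $A^U$ is. In that case, if $A\to A'$ is a finite homomorphism of $G$-algebras, then $A^U\to A'^U$ is finite \cite[Sect.~16]{Gr}. If $A\to A'$ is surjective, every eigenvector of $A'$ has a $q$-th power which lifts to an eigenvector of $A$. Similarly, if $Y\subseteq X$ is an orbit closure, every eigenvector of $k(Y)$ has a $q$-th power which lifts to an eigenvector in $\mc O_{X,Y}$ \cite[Thm.~1.1, 1.3]{Kn1}.
\item If $H$ is reduced, then $(N_G(H)/H)^0$ is a torus of dimension $\dim(\mc V\cap-\mc V)$. For any $H$ we have $\mc V=\Lambda^*_{\mb R}$ if and only if $G/H$ is \emph{horospherical}, that is, has a $U^-$-fixed point \cite[Thm.~6.1, Cor.~6.2]{Kn1}. The stabiliser of such a point lies between $DQ$ and $Q$ for a parabolic $Q\supseteq TU^-$.
\item $\mc V$ is defined by inequalities $\langle\sigma,v\rangle\le0$, $\sigma\in\Sigma$, where the \emph{spherical roots} $\sigma$ are nonnegative combinations of simple roots. If $p\ne2$, then $(\sigma,\sigma')\le0$ for distinct $\sigma,\sigma'\in\Sigma$ and a Weyl group invariant scalar product \cite[Thm.~4.5]{Kn4}.
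\item Let $s$ be an eigensection of an ample $G$-linearised line bundle on $X$ whose nonvanishing locus $X_s$ is affine, and let $P$ be the stabiliser of the line $ks$. Then $R_uP$ acts properly on $X_s$, the geometric quotient $X_s/R_uP$ exists and is affine, and some closed subset $M$ of $X_s$ is finite and surjective over it \cite[Satz~1.2]{Kn2}.
\end{enumerate}
We record two consequences of (S1). First, for $G$-stable prime ideals $I,J$ of $A$ we have
$$I^U\subseteq J^U\ \Longrightarrow\ I\subseteq J.\eqno(*)$$
Otherwise we could lift a power of an eigenvector in $I/(I\cap J)$ to an element of $I^U\sm J$. Secondly, if $X$ is affine, the eigenvectors of $k[X]$ separate the $U$-orbits in the open $B$-orbit of any $G$-orbit $Y$. Indeed the eigenvectors of $k(Y)$ do so, and they are quotients of eigenvectors of $k[\ov Y]$.

\section{Stabilisers and local structure}\label{s.local}
In this section $p\ne2$. The first lemma uses the reduction to rank one from \cite[Sect.~3]{Kn3}, where the connectedness of unipotent stabilisers is also studied. We give a full proof of what we need.

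\begin{lem}\label{lem.stab}
Let $y$ be a point of a spherical variety.
\begin{enumerate}[{\rm(i)}]
\item $U_y$ is connected.
\item If $Q\supseteq B$ is parabolic and $(R_uQ)_y$ is finite, then $(R_uQ)_y$ is trivial.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P_\alpha$ be the minimal parabolic of a simple root $\alpha$. Suppose that $By$ is open in $P_\alpha y$ and different from it. Then the image $K$ of $(P_\alpha)_y$ in ${\rm Aut}(P_\alpha/B)={\rm PGL}_2$ is a proper subgroup, and the $K$-orbit of the base point is dense in $\mb P^1$. There are two cases. If $K$ normalises a maximal torus, it has no unipotent element $\ne1$, since $p\ne2$. Otherwise $K$ lies between a Borel subgroup and its unipotent radical. In both cases the unipotent elements of $K$ that fix a given point form a connected group, which is trivial for the points of the dense orbit. Hence
$$U_y\subseteq R_uP_\alpha,\text{ and }U_{y'}/(R_uP_\alpha)_{y'}\text{ is connected for all }y'\in P_\alpha y.\eqno(\dagger)$$

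Next let $Q\supseteq B$ be a parabolic such that $By$ is open in $Qy$, and let $S$ be a maximal torus of $B_y$. We claim that the centraliser $U_y^S$ of $S$ in $U_y$ satisfies
$$U_y^S\subseteq R_uQ.\eqno(\ddagger)$$
The maximal tori of $B_y$ are conjugate and $N_B(S)=B^S$, so $(By)^S=B^Sy$. Thus $B^Sy$ is open in $Q^Sy$. So to prove $(\ddagger)$ we may replace $G,Q,B$ by the centralisers of $S$, and assume that $S$ is central.

Put $\Omega=\{g\in Q\,|\,gy\in By\}$, and for $g\in\Omega$ put $\Gamma(g)=G_y\cap g^{-1}Ug$. Let $P_\alpha\subseteq Q$ and $g\in\Omega$. The tori of $B_{gy}$ are central, so $(P_\alpha)_{gy}$ does not map onto ${\rm PGL}_2$, and $(\dagger)$ applies to $gy$. It gives $\Gamma(g)=G_y\cap g^{-1}(R_uP_\alpha)g$. Therefore $\Gamma(hg)=\Gamma(g)$ whenever $h\in P_\alpha$ and $hg\in\Omega$. Choose minimal parabolics such that the product map $P_{\alpha_n}\times\cdots\times P_{\alpha_1}\to Q$ is onto. The tuples whose partial products $h_i\cdots h_1$ all lie in $\Omega$ form a nonempty open set. So $\Gamma(g)=\Gamma(1)=U_y$ for a dense set of $g\in Q$. Hence $U_y\subseteq\bigcap_{g\in Q}g^{-1}Ug=R_uQ$, which proves $(\ddagger)$.

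(i). First let $By$ be open in $Gy$. Then $U_y^S=1$ by $(\ddagger)$ with $Q=G$. For $u\in U_y$ the maximal tori $S$ and $uSu^{-1}$ of $B_y^0=U_y^0S$ are conjugate under $U_y^0$. So $U_y=U_y^0U_y^S$ is connected.

We continue by descending induction on $\dim By$. If $By$ is not open in $Gy$, then it is not open in $P_\alpha y$ for some $\alpha$. Let $y_0$ lie in the open $B$-orbit of $P_\alpha y$. By induction and $(\dagger)$ the group $(R_uP_\alpha)_{y_0}=U_{y_0}$ is connected. So is its conjugate $(R_uP_\alpha)_y$, and then so is $U_y$ by $(\dagger)$.

(ii). After translating $y$ by an element of $Q$ we may assume that $By$ is open in $Qy$. The torus $S$ normalises the finite group $(R_uQ)_y$, hence centralises it. So $(R_uQ)_y=U_y^S$ by $(\ddagger)$. This is the fixed point group of a torus in a connected unipotent group, so it is connected.
\end{proof}

\begin{prop}\label{prop.slice}
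Let $X$ be a spherical variety and $x\in X$. There exist a connected reductive group $G_1$ and an affine spherical $G_1$-variety $X_1$ with a fixed point $x_1$ such that the following holds.
\begin{enumerate}[{\rm(i)}]
\item $\dim X_1=\dim X-\dim Gx$, and $X$ is $F$-nilpotent at $x$ if and only if $X_1$ is $F$-nilpotent at $x_1$.
\item Let $f:\tilde X\to X$ be a projective surjective $G$-morphism with connected fibres and $\tilde X$ spherical. Then there is a $G_1$-morphism $f_1:\tilde X_1\to X_1$ with the same properties such that $f^{-1}(x)$ and $f_1^{-1}(x_1)$ have isomorphic perfections.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $Bx$ is open in $Y=Gx$ and, by Sumihiro's theorem \cite{Su}, that $X$ is a locally closed $G$-stable subvariety of some $\mb P(V)$. By (S1) the homogeneous coordinate ring of $\ov X$ contains a homogeneous eigenvector $s$ of positive degree which vanishes on $\ov X\sm X$ and on $\ov Y\sm Bx$, but not on $Bx$. Then $W=X_s$ is affine and $Bx=W\cap\ov Y$. Let $P$ and $M$ be as in (S4), and put $N=R_uP$, $L=P/N$, $Z=W/N$ and $\tilde W=f^{-1}(W)$.

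\emph{Step 1: we split off $N$.} The stabilisers of $N$ in $W$ are finite, since the action is proper. So they are trivial by Lemma~\ref{lem.stab}(ii). Thus $N\times W\to W\times_ZW$ is proper and bijective, and is an isomorphism on perfections. It follows that $W_\perf\to Z_\perf$ is an $N_\perf$-torsor for the $v$-topology, trivialised by the finite cover $M\to Z$.

On perfect schemes this topology is subcanonical, and $H^1_v(Z_\perf,\mc O)=0$ as $Z$ is affine \cite[Thm.~4.1]{BS}. Since $N$ is an iterated extension of additive groups, the torsor is trivial. So there is an equivariant morphism $W_\perf\to N_\perf$. It comes from an $N$-equivariant morphism $W\to N/K$, where $K$ is a Frobenius kernel of $N$.

Let $W'\subseteq W$ and $\tilde W'\subseteq\tilde W$ be the schematic fibres over the base point of $N/K$. Then $W=N\times^KW'$ and $\tilde W=N\times^K\tilde W'$. As $K$ is infinitesimal, the quotient $\tilde Z=\tilde W/N=\tilde W'/K$ exists. Both $Z$ and $\tilde Z$ are spherical $L$-varieties, and $f$ induces a projective $L$-morphism $g:\tilde Z\to Z$. The maps $N\times W'\to W$ and $W'\to Z$, and their analogues for $\tilde W$, are finite and bijective. So after perfection $f:\tilde W\to W$ becomes ${\rm id}\times g:N\times\tilde Z\to N\times Z$.

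\emph{Step 2: we split off a torus.} Let $z\in Z$ be the image of $x$. The orbit $Lz=Bx/N$ is closed, so it is the unique closed orbit in $Z$. A Borel subgroup of $L$ is transitive on it, so $L_z^0$ is transitive on the flag variety of $L$. The flag variety of $L_z^0$ then maps onto that of $L$. By dimension, $L_z^0$ contains a maximal unipotent subgroup of $L$, and by transitivity it contains all of them. So $DL\subseteq L_z$, and $Lz$ is isomorphic to a torus, say of dimension $r$.

By (S1) there are eigenvectors $\varphi_1,\dots,\varphi_r\in k[Z]$ with $\varphi_i(z)=1$ whose weights are independent characters of $L$. They are $L$-semi-invariant and nonzero on the closed orbit, so they are units. They define a morphism $\varphi:Z\to S=\mb G_m^r$, equivariant for a surjective homomorphism $L\to S$. Let $G_1$ be the identity component of the kernel, and let $S'$ be a central subtorus of $L$ for which $S'\to S$ is an isogeny. If $Z'\subseteq Z$ and $\tilde Z'\subseteq\tilde Z$ are the schematic fibres over $1\in S$, then
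$$Z\times_SS'\cong S'\times Z',\qquad\tilde Z\times_SS'\cong S'\times\tilde Z'.$$
An isogeny is a finite bijective morphism followed by an \'etale one. So these schemes have the same perfections as finite \'etale covers of the normal varieties $Z$ and $\tilde Z$. In particular, the normalisation maps of $Z'_{\rm red}$ and $\tilde Z'_{\rm red}$ are bijective.

Let $X_1$ be the normalisation of the connected component of $Z'_{\rm red}$ through $z$, and let $x_1$ be the point over $z$. The inverse image of this component under $g$ is connected. Let $\tilde X_1$ be its normalisation. The open $B$-orbit of $Z$ meets $Z'$ in a dense set, which is a single orbit of the kernel of $B/N\to S$, and the same holds for $\tilde Z$. So $X_1$ and $\tilde X_1$ are spherical $G_1$-varieties. The point $x_1$ is fixed, since $Lz\cap Z'$ is finite. Now (ii) is clear from the construction, and (i) follows from (N1).
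\end{proof}

\begin{lem}\label{lem.grading}
Let $X$ be an affine embedding of a spherical homogeneous space $G/H$ with $H$ reduced. If $X$ has a fixed point, then $k[X]$ has a $G$-stable nonnegative grading with $k[X]_0=k$.
\end{lem}
\begin{proof}
Let $\mc W\subseteq\Lambda_{\mb R}$ be the cone spanned by the weights of $k[X]^U$. Eigenvectors of nonzero weight vanish at the fixed point. So a valuation $v\in\mc V$ centred at this point is positive on $\mc W\sm\{0\}$.

Let $\chi\in\mc W$ lie in the span of $\Sigma$. Write $\chi=\chi_+-\chi_-$, where $\chi_+$ and $\chi_-$ are nonnegative combinations of disjoint subsets of $\Sigma$. Since $\chi$ is dominant, (S3) gives
$$(\chi_-,\chi_-)=(\chi_+,\chi_-)-(\chi,\chi_-)\le0.$$
So $\chi=\chi_+$ and $\langle\chi,v\rangle\le0$, whence $\chi=0$. Thus the strictly convex cone $\mc W$ meets the span of $\Sigma$ only in $0$. Therefore some rational $v_0\in\Sigma^\perp=\mc V\cap-\mc V$ is positive on $\mc W\sm\{0\}$.

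The torus $A=(N_G(H)/H)^0$ stabilises the lines $kf_\chi$. So it fixes all invariant valuations, and it acts on $k[X]$. A cocharacter $\lambda$ of $A$ gives a $G$-stable grading of $k[X]$ with $\deg f_\chi=\langle\chi,v_\lambda\rangle$ for some $v_\lambda\in\mc V\cap-\mc V$. Every nonzero graded piece contains an eigenvector, so $\lambda\mapsto v_\lambda$ is injective. By (S2) some $v_\lambda$ is a positive multiple of $v_0$. For this grading all eigenvectors in the ideal of the fixed point have positive degree. Hence this ideal lies in positive degrees.
\end{proof}

\begin{lem}\label{lem.closure}
Let $Y$ be a $G$-orbit closure in a spherical variety $X$ and let $Y^\nu$ be its normalisation.
\begin{enumerate}[{\rm(i)}]
\item If $X$ is proper over an affine, then for some $q$ the $q$-th power of every element of $k[Y^\nu]$ comes from $k[X]$.
\item The map $Y^\nu\to Y$ is bijective.
\end{enumerate}
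\end{lem}
\begin{proof}
(i). We have to show that the finite morphism $g:\Spec k[Y^\nu]\to\Spec k[X]$ of spherical varieties is injective. Let $t\in k[Y^\nu]$ be an eigenvector. By (S1) some $t^q$ lifts to an eigenvector $\tilde t\in\mc O_{X,Y}$. By the finiteness assertion in (S1), a positive multiple of the weight of $t$ is a weight of $k[X]^U$. So a power of $\tilde t$ is regular on $X$, and by normality $\tilde t\in k[X]$.

Now let $g(y_1)=g(y_2)=y$. After a translation we may assume that $By_i$ is open in $Gy_i$ for $i=1,2$. By the above, all eigenvectors of $k[Y^\nu]$ agree at $y_1$ and $y_2$. So $Gy_1=Gy_2$ by $(*)$, and then $y_2=uy_1$ for some $u\in U$. Clearly $u\in U_y$. This group is connected by Lemma~\ref{lem.stab}(i), so it acts trivially on the finite set $g^{-1}(y)$. Thus $y_1=y_2$.

(ii). By Sumihiro's theorem we may assume that $X$ is projective. Now apply (i) to the spectrum of the section ring of an ample $G$-linearised line bundle, which is a spherical $G\times\mb G_m$-variety.
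\end{proof}

\section{Acyclicity}\label{s.acyclic}
In this section $p$ is arbitrary. The description of orbits by faces in Step~1 below is Brion's \cite{Bri1}. We include the argument because we need it in characteristic $p$.

\begin{prop}\label{prop.acyclic}
Let $X$ be a spherical variety such that $f:X\to Z=\Spec k[X]$ is projective, and let $z\in Z$ be a fixed point. Then $\Phi=f^{-1}(z)$ is acyclic. In particular, every projective spherical variety is acyclic.
\end{prop}
\begin{proof}
Choose an ample $G$-linearised line bundle $\mc L$ with an eigensection $s$. Put $R=\bigoplus_{n\ge0}H^0(X,\mc L^n)$ and
$$\Delta=\{\chi\in\Lambda_{\mb R}\,|\,\langle\chi,v_D\rangle+\ord_D(s)\ge0\text{ for all $B$-stable prime divisors }D\},$$
where $v_D$ is the valuation of $D$. For $n>0$ the $s^nf_\chi$ with $\chi\in n\Delta\cap\Lambda$ form a basis of $R_n^U$. So $X_\Delta=\Proj R^U$ is the toric variety of the polyhedron $\Delta$, which has full dimension since $\mc L$ is ample.

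The recession cone $\mc W$ of $\Delta$ is spanned by the weights of $k[Z]^U$. It contains no line, because eigenvectors of nonzero weight vanish at $z$. Let $\mc C\subseteq\Lambda_{\mb R}^*$ be the open convex set of forms that are positive on $\mc W\sm\{0\}$. For a face $E$ of $\Delta$, let $\mc N(E)$ be the relatively open cone of forms whose minimum on $\Delta$ is attained exactly on $E$. The cones $\mc N(E)$ with $E$ bounded partition $\mc C$.

\emph{Step 1: orbits and faces.} Let $Y\subseteq X$ be a $G$-orbit and let $I_Y\subseteq R$ be its ideal. The eigenvectors outside the prime ideal $I_Y$ correspond to a face $\Delta_Y$ of $\Delta$, which is nonempty by (S1). By $(*)$ we have $Y'\subseteq\ov Y$ if and only if $\Delta_{Y'}\subseteq\Delta_Y$. By $(*)$ for $k[Z]$ we have $Y\subseteq\Phi$ if and only if $\Delta_Y$ is bounded.

Let $v\in\mc V$ have centre $\ov Y$. The order of an eigenvector $s^nf_\chi\in R$ along $v$ is $n\ord_v(s)+\langle\chi,v\rangle$. It is nonnegative, and it is zero exactly when $s^nf_\chi\notin I_Y$. So $v\in\mc N(\Delta_Y)$. Conversely, a rational $v\in\mc V\cap\mc C$ has a centre in $Z$, hence in $X$. We conclude that the faces $\Delta_Y$ with $Y\subseteq\Phi$ are exactly the bounded faces $E$ for which $\mc N(E)$ meets $\mc V$. We call them \emph{orbit faces}.

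\emph{Step 2: an orbit $Y\subseteq\Phi$ is horospherical if and only if all faces of $\Delta_Y$ are orbit faces.} The normalisation $Y'$ of $\ov Y$ is a projective spherical variety, and its section ring is finite over $R/I_Y$. By (S1) its polytope is a translate of $\Delta_Y$, and an orbit of $Y'$ has the same face as its image in $\ov Y$. We apply Step~1 to $Y'$. If $Y$ is horospherical, then $\mc V(Y)$ is the whole space, so all faces of $\Delta_Y$ are orbit faces. Conversely, if they are, then the convex cone $\mc V(Y)$ contains an inner normal of every facet of the polytope $\Delta_Y$. So it is the whole space, and $Y$ is horospherical by (S2).

\emph{Step 3: all faces of a bounded face $E$ are orbit faces if and only if $\mc N(E)$ meets $\mc V^\circ$.} For a face $E'$ of $E$ the cone $\mc N(E)$ lies in the closure of $\mc N(E')$. So if $\mc N(E)$ meets $\mc V^\circ$, then so does $\mc N(E')$. Conversely, assume that all faces of $E$, including $E$ itself, are orbit faces. The image of $\mc V$ in $\Lambda_{\mb R}^*/\mb R\mc N(E)$ contains an inner normal of every facet of $E$, so it is everything. Then the image of $\mc V^\circ$ is everything too. So there is $w\in\mc V^\circ\cap\mb R\mc N(E)$. For $v\in\mc N(E)\cap\mc V$ and small $\varepsilon>0$ we get $v+\varepsilon w\in\mc N(E)\cap\mc V^\circ$.

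Thus the horospherical orbits in $\Phi$ correspond bijectively to the members of the polyhedral complex
$$\mc H=\{E\,|\,\mc N(E)\cap\mc C\cap\mc V^\circ\ne\emptyset\}.$$
This complex is nonempty, since $U^-$ has a fixed point in $\Phi$.

\emph{Step 4: the fixed point set.} Consider the rational map $\psi:X\dashrightarrow X_\Delta$ given by $R^U\subseteq R$. It is defined on the open $B$-orbit of each $G$-orbit $Y$, and maps it onto the $T$-orbit that belongs to $\Delta_Y$. The fibres of this map are the $U$-orbits. Indeed, by (S1) every eigenvector of $k(Y)$ has a $q$-th power which is a quotient of two eigenvectors of $R$ of the same degree.

If $Y$ is horospherical, the description of the stabiliser in (S2) shows that $Y^{U^-}$ is a single $T$-orbit, which lies in the open $B$-orbit and meets each $U$-orbit in it exactly once. So $\psi$ restricts to a bijective morphism
$$\Phi^{U^-}\to X_{\mc H}=\bigcup_{E\in\mc H}X_E,$$
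where $X_E\subseteq X_\Delta$ is the complete toric subvariety of $E$. This morphism is proper, hence finite. By Lemma~\ref{lem.fixed} we get $H^*(\Phi,\Fp)\cong H^*(X_{\mc H},\Fp)$.

\emph{Step 5: convexity.} The closed coverings of $X_{\mc H}$ by the $X_E$ and of $|\mc H|=\bigcup_{E\in\mc H}E$ by the $E$ have the same nerve. In both, all nonempty intersections are acyclic. So $H^*(X_{\mc H},\Fp)$ is the ordinary cohomology of the polyhedron $|\mc H|$.

Choose a compact convex set $K\subseteq\mc C\cap\mc V^\circ$ which meets $\mc N(E)$ for all $E\in\mc H$. The set
$$\{(\chi,v)\in|\mc H|\times K\,|\,v\text{ attains its minimum on }\Delta\text{ at }\chi\}$$
is compact, and its projections to $|\mc H|$ and to $K$ have nonempty convex fibres. By the Vietoris--Begle theorem $|\mc H|$ has the cohomology of $K$, which is that of a point.
\end{proof}

\section{Singularities, vanishing and Frobenius splitting}\label{s.main}

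\begin{thm}\label{thm.nil}
Assume $p\ne2$. Then every spherical variety is $F$-nilpotent, and so is every $G$-orbit closure in it.
\end{thm}
\begin{proof}
We prove the first assertion by induction on the dimension, for all groups at once. Let $X$ be spherical of positive dimension and let $x\in X$. By Proposition~\ref{prop.slice}(i) and induction, $X$ is $F$-nilpotent at all points that are not fixed. By the same proposition we may assume that $X$ is affine and that $x$ is fixed. It is then the only fixed point.

By (N1) we may replace $X$ by its normalisation in the purely inseparable extension $k(G/H_{\rm red})$ of $k(X)$. Now Lemma~\ref{lem.grading} gives a $G$-stable grading of $k[X]$ with vertex $x$. The variety $\Proj k[X]$ is projective and spherical, so it is acyclic by Proposition~\ref{prop.acyclic}. By Lemma~\ref{lem.cone}, $X$ is $F$-nilpotent at $x$.

The normalisation of an orbit closure is spherical. So the second assertion follows from the first, Lemma~\ref{lem.closure}(ii) and (N1).
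\end{proof}

A line bundle $\mc L$ is \emph{semi-ample} if it has a globally generated positive power. On a complete variety we write $\kappa(\mc L)$ for its Iitaka dimension.

\begin{thm}\label{thm.van}
Assume $p\ne2$ and let $X$ be a spherical variety.
\begin{enumerate}[{\rm(i)}]
\item For every proper morphism $f:X\to S$ to a scheme of finite type and all $i\ge1$, we have $R^if_*\Fp=0$, and $F$ is nilpotent on $R^if_*\mc O_X$.
\item If moreover $f$ is birational and $S$ is a normal variety, then the Cartier operator is nilpotent on $\omega_S/f_*\omega_X$ and on $R^if_*\omega_X$ for $i\ge1$.
\item Assume that $X$ is proper over an affine. Let $\mc L$ be a semi-ample line bundle and let $Y$ be a $G$-orbit closure. Then there is a power $q$ of $p$ such that for all $n\ge1$:
\begin{enumerate}[{\rm(a)}]
\item the Frobenius map $H^i(X,\mc L^n)\to H^i(X,\mc L^{nq})$ is zero for $i\ge1$;
\item the $q$-th power of every section in $H^0(Y,\mc L^n)$ extends to $X$;
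\item if $X$ is complete, the Frobenius map $H^i(X,\mc L^{-n})\to H^i(X,\mc L^{-nq})$ is zero for $i\ne\kappa(\mc L)$.
\end{enumerate}
\end{enumerate}
\end{thm}
\begin{proof}
(i). By Stein factorisation we may assume that $f_*\mc O_X=\mc O_S$. By Blanchard's lemma \cite[Thm.~7.2.1]{Bri2}, $G$ acts on $S$ so that $f$ is equivariant. Thus $S$ is spherical.

First let $f$ be projective. Apply Proposition~\ref{prop.slice}(ii) at a point of $S$, and then Proposition~\ref{prop.acyclic} to the Stein factorisation of $f_1$. This shows that all closed fibres of $f$ are acyclic. So $Rf_*\Fp=\Fp$ by proper base change. In general, the equivariant Chow lemma \cite{Su} gives a projective birational $G$-morphism $\pi:\tilde X\to X$ with $\tilde X$ quasi-projective and spherical. The projective case applies to $\pi$ and to $f\pi$, so again $Rf_*\Fp=\Fp$. Now use (N3).

(ii). By (i), Frobenius is nilpotent on the cohomology sheaves of the bounded complex $\tau^{\ge1}Rf_*\mc O_X$. So an iterate of it is zero on this complex in the derived category. By Grothendieck duality, the trace map $Rf_*\omega_X^\bullet\to\omega_S^\bullet$ induces isomorphisms on cohomology modulo nilpotent Cartier modules. Both $X$ and $S$ are spherical. So by Theorem~\ref{thm.nil} the cohomology sheaves of their dualising complexes other than $\omega_X$ and $\omega_S$ are nilpotent. The assertion follows from the hypercohomology spectral sequence.

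(iii). After replacing $G$ by a finite cover we may assume that $\mc L$ is $G$-linearised. Then $V=\Spec_X\bigoplus_{n\ge0}\mc L^n$ is a spherical $G\times\mb G_m$-variety. Put $R=k[V]$. Since $\mc L$ is semi-ample, $f:V\to\Spec R$ is proper. As $H^i(V,\mc O_V)=\bigoplus_{n\ge0}H^i(X,\mc L^n)$, assertion (a) follows from (i). Assertion (b) is Lemma~\ref{lem.closure}(i) for the subvariety $V|_Y$ of $V$.

Now let $X$ be complete and put $\kappa=\kappa(\mc L)$. Then $\dim R=\kappa+1$. Let $Z^*$ be the complement of the vertex in $\Spec R$. Then $V^*=f^{-1}(Z^*)$ is the complement of the zero section, and
$$H^i(V^*,\mc O)=\bigoplus_{n\in\mb Z}H^i(X,\mc L^n).$$
Consider the terms $H^a(Z^*,R^bf_*\mc O_V)$ of the Leray spectral sequence. For $b>0$, $F$ is nilpotent on them by (i). For $b=0$ and $a\ge1$ we get $H^{a+1}_{\mf m}(R)$, on which $F$ is nilpotent unless $a=\kappa$, by Theorem~\ref{thm.nil}. This proves (c) for $i\ge1$. For $i=0\ne\kappa$ we have $H^0(X,\mc L^{-n})=0$.
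\end{proof}

A normal variety $X$ is \emph{globally $F$-regular} if for every effective Weil divisor $D$ the map $\mc O_X\to F^e_*\mc O_X(D)$ splits for some $e\ge1$. For affine varieties this is strong $F$-regularity. The passage to a multigraded section ring in the next proof follows Hashimoto \cite{Ha}.

\begin{thm}\label{thm.reg}
Assume $p\ne2$. Let $X_0$ be a nonempty open subset, not necessarily $G$-stable, of a spherical variety $X$. Then $X_0$ is Frobenius split if and only if it is globally $F$-regular.
\end{thm}
\begin{proof}
Only the ``only if'' part needs proof. Let $X'$ be the smooth locus of $X$. Its $B$-stable prime divisors $D_1,\dots,D_m$ generate ${\rm Pic}(X')$, and we may assume that their line bundles are $G$-linearised. Put
$$\mc R=\bigoplus_{a\in\mb Z^m}\mc O_{X'}\Big(\sum_ia_iD_i\Big),\qquad V=\Spec_{X'}\mc R,\qquad R=k[V].$$
Then $V$ is a smooth spherical $G\times\mb G_m^m$-variety, and $\omega_V$ is trivial. The algebra $R^U$ is the monoid algebra of a rational polyhedral cone, so $R$ is finitely generated by (S1).

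The complement of any affine open subset of $X'$ is the zero set of a homogeneous element of $R$. So $V$ is an open subset of $\Spec R$. Its complement has codimension $\ge2$, since $k[V]=R$. Hence $\Spec R$ is a spherical variety with trivial canonical module. It is $F$-nilpotent by Theorem~\ref{thm.nil}.

The ring $R'=H^0(X_0\cap X',\mc R)$ is the localisation of $R$ at an equation of the divisorial part of $X\sm X_0$. A splitting of $X_0$ gives maps $F_*\mc R_{pa}\to\mc R_a$ over $X_0\cap X'$. Extended by zero on the other summands, they split $R'$. By (N2) the ring $R'$ is $F$-rational and Cohen--Macaulay. Its canonical module is trivial, so it is Gorenstein and therefore strongly $F$-regular.

Let $D$ be an effective divisor on $X_0$ and let $c\in R'$ be a homogeneous equation of $D$. There is an $R'$-linear map $\varphi:F^e_*R'\to R'$ with $\varphi(c)=1$, and we may take it to be homogeneous. It induces a map $F^e_*\mc O(D)\to\mc O$ on $X_0\cap X'$ which sends the canonical section to $1$. By normality this map extends to $X_0$.
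\end{proof}

\begin{rems}\label{rems}
1. Let $p\ne2$ and let $Y$ be an orbit closure in a spherical variety. By Theorem~\ref{thm.nil} and \cite{PQ}, tight closure and Frobenius closure agree for parameter ideals in the local rings of $Y$. If $Y$ is a closed subvariety of codimension $c$ in a smooth variety $M$, then $\mc H^i_Y(\mc O_M)=0$ for $i\ne c$, by \cite[Thm.~1.1]{Ly}.

2. If $X$ is Frobenius split, then the Frobenius maps in Theorem~\ref{thm.van}(i) and (iii) are injective, so their sources vanish. If $Y$ is compatibly split, then it is normal and Cohen--Macaulay by (N2), and applying the splitting to (iii)(b) shows that restriction of sections to $Y$ is surjective. So for $p\ne2$ the cohomological conclusions of \cite[Thm.~2.1]{Ta} follow from the existence of any compatible splitting. Neither a wonderful compactification nor a splitting by a $(p-1)$-th power is needed.

3. The power of Frobenius in Theorem~\ref{thm.van} cannot be dropped, even when $X$ is smooth and $H$ is reduced. The following variety compactifies a homogeneous space of the kind considered in \cite[Sect.~2]{Kn5}. Let $G={\rm SL}_3$. On $G/TU^-$ let $\mc E_i$, $i=1,2$, be the globally generated homogeneous bundle of rank $2$ with weights $\varpi_i$ and $\varpi_i-\alpha_i$. Let $\mc E$ be the quotient of $\mc E_1\otimes F^*\mc E_2$ by the line subbundle of lowest weight, and put $X=\mb P(\mc E)$.

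The torus $T$ has a dense orbit in the fibre $\mb P^2$ over the base point, so $X$ is spherical. In suitable affine coordinates $(u,w)$ on this fibre, $U_{-\alpha_1}$ translates $u$ separably and fixes $w$, while $T$ scales $w$ by $\alpha_1-p\alpha_2$. So the open orbit is separable, that is, $H$ is reduced.

In the basis of fundamental weights the weights of $\mc E$ are $(1,p)$, $(-1,p+1)$ and $(p+1,-p)$. The line bundle of weight $(a,b)$ has Euler characteristic $\frac12(a+1)(b+1)(a+b+2)$. Hence
$$\chi(X,\mc O(1))=(p+1)(p+3)-\tfrac32(p-1)(p+2)=\tfrac12(12+5p-p^2).$$
This is negative for $p\ge7$. So the globally generated line bundle $\mc O(1)$ has nonzero higher cohomology for these $p$.

4. Theorems~\ref{thm.nil} and~\ref{thm.reg} are false for $p=2$. Let $G={\rm SL}_2^n$ with $n\ge3$, and let $X$ be the symmetric square of $(\mb P^1)^n$. It is spherical. The toric splitting of $(\mb P^1)^{2n}$ commutes with the involution, so $X$ is Frobenius split. But $X$ has the open subset $\Spec k[x_1,\dots,x_n,y_1,\dots,y_n]^{\mb Z/2}$, whose depth at the origin is $n+2<2n$ by \cite{ES}. So $X$ is not Cohen--Macaulay, and hence neither $F$-nilpotent nor globally $F$-regular. We have not determined whether Theorem~\ref{thm.van}(i) holds for $p=2$.
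\end{rems}

\end{document}
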